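\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Lagrangian lattice of an algebraic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the subgroup of the second homology generated by embedded Lagrangian surfaces of positive genus in any smooth projective surface with $p_g>0$. For a minimal surface, it is the orthogonal complement of the canonical and K\"ahler classes. In particular, the rational second homology of every smooth projective surface is spanned by algebraic curves and embedded Lagrangian surfaces.
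\end{abstract}

\maketitle

\section{Introduction}

Vanishing cycles are the classical source of Lagrangian submanifolds in a complex projective surface. They reach only the part of the homology which moves in families, and a rigid surface has none. Donaldson suggested that the lattice spanned by Lagrangian spheres might tell apart homeomorphic Horikawa surfaces, the expectation being that it is no larger than the lattice of vanishing cycles \cite[Remark 2.12]{Au}. Akhmedov, Auroux and Katzarkov \cite{AAK}, following \cite{AK}, have recently shown that these surfaces are symplectomorphic, and that their Lagrangian spheres span all of $K^\perp$. Here we study the same lattice problem on an arbitrary surface, allowing Lagrangians of higher genus. All Lagrangian surfaces will be closed, connected, oriented and \emph{embedded}. We identify homology and cohomology by Poincar\'e duality.

\begin{definition}
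For a compact K\"ahler surface $(X,\omega)$ with $p_g>0$, let $\Lambda\subset H_2(X,\Z)$ be the group of classes orthogonal to $[\omega]$, to the canonical class $K$, and to the exceptional curves (those contracted in the minimal model).
\end{definition}

The adjunction inequality forces every Lagrangian surface of positive genus to lie in $\Lambda$. There is no other linear constraint:

\begin{theorem}\label{thm:lattice}
Let $X$ be a smooth projective surface with $p_g>0$, and let $\omega$ be a K\"ahler form with $[\omega]\in NS(X)\otimes\R$. Then the Lagrangian surfaces of positive genus generate exactly $\Lambda$, and every element of $\Lambda$ is a difference of two of them. If $X$ is minimal, the Lagrangian surfaces of all genera generate $\{K,[\omega]\}^\perp$.
\end{theorem}

So, when all genera are allowed, the lattice considered by Donaldson equals $K^\perp$ for \emph{every} canonically polarized surface with $p_g>0$. This follows from a more precise result, in which we fix a norm on $H^2(X,\R)$.

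\begin{theorem}\label{thm:cone}
Let $\Omega$ be a nonzero holomorphic $2$--form on a compact K\"ahler surface $(X,\omega)$. There is $\epsilon>0$ such that every $A\in\Lambda$ satisfying
$$\|A-t[\Re\Omega]\|<\epsilon t\quad\text{for some }t>1/\epsilon$$
is represented by a Lagrangian surface $L$. Moreover, $\pi_1(L)\to\pi_1(X)$ is onto, and $L$ bounds no nonconstant holomorphic disc for some tame almost-complex structure.
\end{theorem}

\begin{corollary}\label{cor:all}
Let $X$ be any smooth projective surface, with a K\"ahler form whose class lies in $NS(X)\otimes\R$. Then $H_2(X,\Q)$ is spanned by algebraic curves and Lagrangian surfaces. There is a Lagrangian surface of genus at least $2$ if and only if $p_g>0$.
\end{corollary}

This applies for instance to compact ball quotients, which are rigid and contain no Lagrangian spheres.

Immersed Lagrangian representatives are provided by the Gromov--Lees h--principle (see \cite{SW}). The difficulty is to make them embedded, since only double points of one sign can be removed by oriented Lagrangian surgery. On K3 surfaces and tori one can use hyperk\"ahler rotation. The closest earlier work is that of Bennequin and L\^e \cite{BL}. For a minimal surface of general type with odd $p_g$ and a smooth connected canonical curve, they find an open cone of classes which have Lagrangian multiples. They combine the results of Donaldson and Auroux with Duval's work on rational convexity, so the idea of obtaining Lagrangians from Donaldson's construction goes back to them. Theorem \ref{thm:cone} makes no assumption on the surface or on its canonical divisor, which may be singular, reducible and non-reduced. It also does not pass to multiples, and this is what determines the lattice. Our proof does not use \cite{BL}.

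We first apply Donaldson's method \cite{Do} to $\Re\Omega$, which is symplectic away from the canonical divisor $D$. Following Auroux, Gayet and Mohsen \cite{AGM}, we keep the zero sets away from $D$. The restriction of the K\"ahler form to these surfaces is small, but their diameter is large, and the main estimate says that this restriction has a small \emph{primitive}. This handles the classes orthogonal to every component of $D$. To reach all of $\Lambda$, we deform the complex structure near $D$ so that the components of $D$ merge.

The paper is arranged as follows. Section \ref{s:prelim} sets up the class of structures we work with, and Section \ref{s:deform} deforms the canonical divisor. Section \ref{s:normal} gives a normal form near the divisor. The approximately holomorphic surfaces are constructed in Section \ref{s:ah} and made Lagrangian in Section \ref{s:lag}. Section \ref{s:end} completes the proofs.

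Our Lagrangians have large genus. We say nothing about which classes contain spheres, and we do not decide whether every class of positive square in $\Lambda$ has a Lagrangian multiple.

\section{Preliminaries}\label{s:prelim}

\subsection{Admissible triples}

\begin{definition}
An \emph{admissible triple} on a closed connected $4$--manifold $X$ consists of an almost-complex structure $I$ and closed $2$--forms $\alpha,\omega$ such that:
\begin{itemize}
\item[(i)] $\omega$ tames $I$, $\alpha$ is $I$--anti-invariant, and $\alpha\wedge\omega=0$;
\item[(ii)] near the zero set $D$ of $\alpha$, the structure $I$ is integrable, $\omega$ is K\"ahler, and $\alpha=\Re\Omega$ for a holomorphic $2$--form $\Omega$ which vanishes on no open set.
\end{itemize}
\end{definition}

Thus $D$ is a compact complex curve, possibly empty. Sections \ref{s:normal}--\ref{s:lag} prove:

\begin{theorem}\label{thm:tech}
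Let $(I,\alpha,\omega)$ be admissible. Let $A_n$ be integral classes orthogonal to $[\omega]$ and to all irreducible components of $D$, with $2\pi A_n/k_n\to[\alpha]$ for some real numbers $k_n\to\infty$. Then for large $n$ there exist:
\begin{itemize}
\item a connected embedded surface $\Sigma\subset X\setminus D$ in the class $A_n$, with $\alpha|_\Sigma>0$ and $\pi_1(\Sigma)\to\pi_1(X)$ onto;
\item a closed form $\tau$, cohomologous to $\omega$, which tames $I$ and vanishes on $\Sigma$.
\end{itemize}
\end{theorem}

\begin{lemma}
It suffices to prove Theorem \ref{thm:tech} when $D$ has simple normal crossings.
\end{lemma}

\begin{proof}
Let $\pi:\tilde X\to X$ be an embedded resolution of $D$, and $P\subset D$ the finite set over which it is not an isomorphism. Pull back $I$, $\alpha$ and $A_n$, and modify $\pi^*\omega$ near $\pi^{-1}(P)$ into a K\"ahler form in the usual way. The hypotheses hold on $\tilde X$; let $\Sigma,\tilde\tau$ be the result.

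The current $T=\pi_*\tilde\tau$ is closed and cohomologous to $\omega$, and $T^{1,1}\ge c\,\omega^{1,1}$ for some $c>0$. By Hodge theory $T=\omega+dS$ with $S$ smooth outside $P$. In holomorphic coordinate balls about $P$ disjoint from $\Sigma$, replace $S$ by $\chi S_\epsilon+(1-\chi)S$, where $S_\epsilon$ is a mollification and $\chi=1$ near $P$. Mollification preserves strict positivity, and $S_\epsilon\to S$ smoothly away from $P$. For small $\epsilon$ we obtain the required smooth form $\tau$.
\end{proof}

\subsection{Estimated transversality}
A section $s$ is \emph{$\eta$--transverse} if $|\partial s|>\eta$ wherever $|s|<\eta$. We use the following local result \cite[Theorem 20]{Do}.

\begin{theorem}[Donaldson]\label{thm:do}
Let $B\Subset B^+$ be concentric balls in $\C^2$. There is an integer $m$ with the following property, for all small $\delta>0$ and $\eta=\delta|\log\delta|^{-m}$. If $f:B^+\to\C$ satisfies $|f|\le1$ and $\|\dbar f\|_{C^1}\le\eta$, then $f-w$ is $\eta$--transverse on $B$ for some constant $w$ with $|w|\le\delta$.
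\end{theorem}

\section{Deforming the canonical divisor}\label{s:deform}

\begin{proposition}\label{prop:deform}
Let $(X,I,\omega)$ be a compact K\"ahler surface with a nonzero holomorphic $2$--form $\Omega$. There are admissible triples $(I',\alpha',\omega')$ arbitrarily $C^\infty$--close to $(I,\Re\Omega,\omega)$, with the same cohomology classes, such that every irreducible component of the zero set of $\alpha'$ is orthogonal to $\Lambda$.
\end{proposition}

\subsection{A local deformation}

\begin{lemma}\label{l:deform}
Let $\Omega$ be a holomorphic $2$--form on a complex surface, with compact zero divisor $D=\sum_{i=1}^r m_iD_i$. Assume that $D_i\cdot(D-D_i)\ge2$ for all $i$. On a fixed regular neighborhood $U$ of $D$, there are complex structures $I'$ and holomorphic forms $\Omega'$, arbitrarily $C^\infty$--close to the given ones, such that:
\begin{itemize}
\item[(a)] $\Omega'$ is cohomologous to $\Omega$, and $I'$ is unchanged near a given finite set;
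\item[(b)] the divisor of $\Omega'$ is not of the form $\sum m_iD_i'$ with $D_i'$ irreducible and homologous in $U$ to $D_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal I=\sum_i\OO(D_i-D)\subset\OO$ and $\QQ=K/\mathcal IK$. Local equations $f_i$ of the $D_i$ are coprime, so $\sum g_i/f_i$ is holomorphic only if each term is. Since $K=\OO(D)$, this gives an exact sequence
$$0\to\textstyle\bigoplus_i\OO_{D_i}(D_i)\to\OO_D(D)\to\QQ\to0.$$
By Riemann--Roch,
\begin{equation}\label{eq:chi}
h^0(\QQ)-h^1(\QQ)=\tfrac12\textstyle\sum_i D_i\cdot(D-D_i)\ge r.
\end{equation}

\emph{Regluing.} Around a general point of each $D_i$, choose a bidisc $\{|x|,|y|<4\}$ in which $\Omega=c\,dx\wedge d(y^{m+1})$, where $m=m_i$ and $c$ is a constant. These bidiscs are disjoint and avoid the given finite set. By Siu's theorem \cite{Si}, the complement in $D$ of their centers has a thin Stein neighborhood $V'$. Let $V\Subset V'$ be a neighborhood of $D\setminus\bigcup\{|x|\le1\}$ which meets each bidisc in $\{|x|>1,\ |y|<\epsilon\}$. Let $\mathcal B$ be the Banach space of bounded holomorphic $2$--forms on $V$.

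For small $\varphi\in\mathcal B$, write $\Omega+\varphi=c\,dx\wedge dF$ over the annulus $1<|x|<2$, with $F(x,0)=0$. The inverse function theorem for bounded holomorphic functions gives a unique expression
$$F=w^{m+1}+\sum_{j=0}^{m-1}a_j(x)\,w^j,$$
with $w(x,y)$ close to $y$ and $a_j$ small, all holomorphic in $\varphi$. Let $\Phi(\varphi)$ be the collection, over all $i$, of the negative parts of the Laurent series of $a_1,\dots,a_{m-1}$. It lies in a Banach space $\mathcal H$ of tuples of bounded holomorphic functions on $|x|>1$ vanishing at infinity.

If $\Phi(\varphi)=0$, then $\Omega+\varphi$ extends holomorphically over $|x|<2$ in the coordinates $(x,w)$. Gluing in these bidiscs gives a new surface with a holomorphic form $\Omega_\varphi$. Interpolating between $y$ and $w$ over the annuli identifies it smoothly with a fixed neighborhood $U$, and the new structure tends to the old one as $\varphi\to0$. The period of $\Omega_\varphi$ on $[D_i]$ is $\pm c\oint a_0\,dx$. Its period on $[D]$ vanishes, because this class is represented by its divisor. So (a) amounts to $r-1$ holomorphic equations.

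\emph{The linearization.} The derivative $T=d\Phi(0)$ takes the image of $\varphi$ in $\QQ$ over the annuli (its jet of order $m-2$ in $y$), and keeps the negative Laurent parts. For $h\in\mathcal H$ put $\tilde h=c\,dx\wedge d(\sum h_jy^j)$. Let $\chi$ cut off from $1$ to $0$ in $2<|x|<3$. Solve $\dbar\gamma=\dbar\chi\wedge\tilde h$ on $V'$ by H\"ormander's $L^2$ method, and set $Sh=\chi\tilde h-\gamma$. Then $S:\mathcal H\to\mathcal B$ is bounded, and $TS-1$ is compact because $\gamma$ is holomorphic across $|x|=1$. Hence $T$ has complemented kernel and closed image.

Suppose $h$ is the negative part of a section $q$ of $\QQ$ over $V$. Then $q-Sh$ extends to $V'$, where it lifts to a $2$--form by Cartan's Theorem B, so $h\in\operatorname{im}T$. The Mayer--Vietoris sequence for $V$ and the bidiscs now gives $\dim\operatorname{coker}T\le h^1(\QQ)$. By Theorem B again, there is a subspace $E\subset\ker T$ mapping isomorphically onto $H^0(\QQ)$.

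Restrict $\Phi$ to the sum of $E$ and a closed complement of $\ker T$. The implicit function theorem reduces $\Phi=0$ and (a) to at most $h^1(\QQ)+r-1$ equations on $E$. By \eqref{eq:chi}, there is a holomorphic arc of solutions
$$\varphi_t=t^N\psi+O(t^{N+1}),\qquad 0\ne\psi\in E.$$

\emph{The divisor changes.} Suppose (b) fails for all small $t$. The components $D_i'$ have different classes in $U$, so monodromy in $t$ does not permute them. The total divisor of the family is therefore $\sum m_i\mathcal D_i$, where $\mathcal D_i$ has central fiber $D_i$. Locally on $V$, the coefficient of $\Omega+\varphi_t$ is a unit times $\prod f_{i,t}^{m_i}$. Suppose that, up to units, $f_{i,t}=f_i+t^lg_i+O(t^{l+1})$ for all $i$. If $l<N$, comparing terms of order $l$ shows that $\sum m_ig_i/f_i$ is holomorphic. Then $f_i$ divides $g_i$, and we can increase $l$. For $l=N$, the same comparison gives $\psi\in\mathcal IK$. Thus the image of $\psi$ in $H^0(\QQ)$ vanishes on $V$, hence everywhere. This is a contradiction.
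\end{proof}

\subsection{Proof of Proposition \ref{prop:deform}}
Let $X\to X_0$ be the minimal model, an isomorphism outside a finite set $P\subset X_0$. The canonical class $K_0$ of $X_0$ is nef. We make a finite sequence of small modifications, during which $(I,\alpha)$ remains pulled back from $X_0$ and $I$ is unchanged near $P$. Let $D_0$ be the divisor of $\alpha$ on $X_0$ at the current stage. Inductively, each effective subdivisor of $D_0$ is homologous to an effective subdivisor of the original canonical divisor.

Suppose that some connected component of $D_0$ is reducible, and let $B$ be one of its irreducible components. We claim that the even integer $B\cdot(K_0-B)$ is positive. If $K_0^2>0$, this is the numerical connectedness of canonical divisors \cite[Chapter VII]{BHPV}. If $K_0^2=0$, then $D_0\cdot B=0$ by nefness, and $B^2<0$ since $B$ meets another component. So Lemma \ref{l:deform} applies to this connected component.

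We extend the resulting structure as follows. Write $\Re\Omega'-\alpha=d\gamma$ on $U$, with $\gamma$ small, and put $\alpha'=\alpha+d(\chi\gamma)$, where $d\chi$ is supported away from $D_0\cup P$. There $\alpha'$ is nondegenerate and close to $\alpha$. So we can interpolate between $I'$ and $I$ while keeping $\alpha'$ anti-invariant. Pull this pair back to $X$.

To correct $\omega$, take a fixed smooth neighborhood of the zero set on which $I'$ is integrable. On it, solve $\dbar\beta=\omega^{0,2}$ using the Dirichlet problem for the elliptic operator $\dbar\dbar^*$ on $(0,2)$--forms. This problem is uniquely solvable by unique continuation, and $\beta\to0$ as $I'\to I$. The form $\omega''=\omega-d(\chi(\beta+\bar\beta))$, for a new cutoff $\chi$, is K\"ahler near the zero set. The $4$--form $\omega''\wedge\alpha'$ is small, has integral zero, and is supported in a fixed compact set away from the zeros. It therefore equals $d(\beta'\wedge\alpha')$ for a small $1$--form $\beta'$ supported away from the zeros. With $\omega'=\omega''-d\beta'$, the new triple is admissible.

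Intersecting with discs transverse to the $D_i$, we see that each new component has class $\sum n_i[D_i]$ in $U$, with $n_i\ge0$ not all zero, and that the new divisor has class $\sum m_i[D_i]$. This preserves the inductive hypothesis. It also shows that the sum of the multiplicities does not increase. When this sum stays constant, (b) says that the number of components increases. Hence the process terminates.

At the end, each connected component of $D_0$ has irreducible support $B$. If $K_0^2>0$, numerical connectedness shows that there is only one. If $K_0^2=0$, then $B^2=B\cdot K_0=0$ and the Hodge index theorem applies. In both cases $B$ is proportional to $K_0$. So on $X$ all components lie in the rational span of $K$ and the exceptional curves. \qed

\section{A normal form near the divisor}\label{s:normal}

From now until the end of Section \ref{s:lag}, $(I,\alpha,\omega)$ is admissible, $D=\bigcup D_i$ has simple normal crossings, and $\Omega$ vanishes to order $b_i-1$ along $D_i$. We write $dd^c=i\partial\dbar$ for the structure $I$.

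\subsection{Coordinates}
Near each point of $D$ there are holomorphic coordinates in which $\Omega=d(z^a)\wedge d(w^b)$, with $a=1$ at smooth points: integrate the coefficient of $\Omega$ in $w$ and take a $b$-th root. At each node we fix such coordinates and call them $(x,y)$.

Identify a neighborhood of $D_i$ with a tube in its normal bundle, by a diffeomorphism which is holomorphic on each fiber, induces the identity on the normal bundle, and is given by $(x,y)$ near the nodes. Such maps exist locally. They can be patched by convex combinations in holomorphic charts, with weights depending only on the base point. Let $p_i$ be the projection to $D_i$, and $\rho_i$ a squared Hermitian norm which is standard near the nodes.

Away from the nodes, $(z,w)$ induce coordinates $(x,y)$ on the normal bundle, with $z=x+yF$ and $w=y(1+yF')$. Here $F,F'$ are smooth, and holomorphic in $y$. We call this an \emph{edge chart}. In both kinds of chart, put $u=x^a$ and $v=y^b$.

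\begin{definition}
A tensor in an edge chart is \emph{negligible} if its coefficients in the coframe $du,d\bar u,dv,d\bar v$ are smooth functions of $(x,|y|,\arg y)$ up to $|y|=0$, and vanish there.
\end{definition}

A derivative of such a coefficient which has order $l$ in $v,\bar v$ is $O(|v|^{1/b-l})$. Expanding $dz\wedge d(w^b)$, and using $dy\wedge dv=0$ and $b\,v\,dy=y\,dv$, we find
\begin{equation}\label{eq:Omega}
\Omega=du\wedge dv+\text{negligible}.
\end{equation}
Since $\Omega$ determines $I$, the difference between $I$ and the complex structure of the normal bundle is negligible too.

\subsection{A conical K\"ahler form}

\begin{proposition}\label{prop:cone}
There is a smooth closed form $\hat\omega$ on $X$, cohomologous to $\omega$, which tames $I$ outside $D$ and satisfies $\hat\omega\wedge\alpha=0$, such that in edge charts
$$\hat\omega=i\,e(u)\,du\wedge d\bar u+i\,e'(u)\,dv\wedge d\bar v+\text{\rm negligible},\qquad e,e'>0.$$
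Near the nodes the same formula holds with constants $e,e'$ and no error term.
\end{proposition}

\begin{proof}
First we make $\omega$ equal to $dd^c(|x|^2+|y|^2)$ near each node. To do so, replace a local potential $\phi$ by the regularized maximum of $\phi+\epsilon\chi\log(|x|^2+|y|^2)$ and $|x|^2+|y|^2-C$, for a cutoff $\chi$, small $\epsilon$, and then large $C$.

The form $p_i^*(\omega|_{D_i})$ has a complex kernel, so it is of type $(1,1)$ and semipositive. Hence $\omega_i=p_i^*(\omega|_{D_i})+dd^c\rho_i$ is K\"ahler near $D_i$, and it equals $\omega$ near the nodes. Radial integration in the fibers gives smooth forms $\lambda,\nu$, vanishing near the nodes, with
$$d\lambda=\omega_i-\omega,\qquad d\nu=\lambda\wedge\alpha.$$
In a smooth metric, and with $r=|y|$, we have $\lambda=O(r)$ and $\nu=O(r^{b+1})$.

Let $\chi$ be a function of $\epsilon\log\rho_i$ which equals $1$ near $D_i$ and is supported in a thin tube, so that $r|d\chi|+r^2|\nabla d\chi|=O(\epsilon)$. Define $\lambda'$ by $\lambda'\wedge\alpha=d\chi\wedge\nu$. On $1$--forms, wedging with $\alpha$ is invertible, with inverse of size $r^{1-b}$. So $\lambda'=O(\epsilon r)$ and $d\lambda'=O(\epsilon)$. Therefore
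$$\omega+d(\chi\lambda+\lambda')=(1-\chi)\omega+\chi\omega_i+O(\epsilon)$$
tames $I$. Its product with $\alpha$ vanishes, since $(\chi\lambda+\lambda')\wedge\alpha=d(\chi\nu)$. Doing this for each $i$, we may assume that $\omega=\omega_i$ near $D_i$.

Choose smooth convex functions $f_i$ on $[0,\infty)$, with $f_i'(t)>0$ for $t>0$, such that $f_i(t)=c_it^{b_i}+c_i'$ near $0$ and $f_i(t)=t$ outside a small interval. Set
$$\hat\omega=\omega+\textstyle\sum_i dd^c\bigl(f_i(\rho_i)-\rho_i\bigr).$$
Near a node this is a sum of two forms in one variable each, and all claims are clear. Elsewhere in the tube about $D_i$, we have $\hat\omega\ge f_i'(\rho_i)\,\omega_i$, because $f_i'\le1$ and $f_i''\ge0$. Close to $D_i$, the form $\hat\omega$ is the sum of $c_i\,dd^c\rho_i^{b_i}$ and a pullback from $D_i$. By \eqref{eq:Omega}, the form $d^c\rho_i^{b_i}$ differs from its value in the normal bundle by $|v|$ times a negligible form. The exterior derivative of such a product is negligible, which gives the stated formula.
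\end{proof}

\subsection{The rotated structure}
On $X\setminus D$, let $g$ be the metric conformal to the Hermitian metric of $\hat\omega^{1,1}$ for which $|\alpha|^2=2$. The forms $\alpha$ and $\hat\omega$ are self-dual and orthogonal. So $\alpha=g(J\cdot,\cdot)$ defines an almost-complex structure $J$, and $\hat\omega$ is $J$--anti-invariant. Put $\kappa=\hat\omega(J\cdot,\cdot)$. \emph{From now on, $\partial$, $\dbar$ and types refer to $J$.}

In edge charts $g$, $J$ and $\kappa$ have coefficients depending only on $u$, up to negligible terms. In particular
$$g=\ell\,|du|^2+\ell^{-1}|dv|^2+\text{negligible},\qquad \ell=(e/e')^{1/2}.$$
Near the nodes the coefficients are constant. So $g$ defines a distance on all of $X$, for which balls of radius $r\le1$ have volume comparable to $r^4$. For some $c\in(0,1)$ and $C>0$ we have
\begin{equation}\label{eq:bounds}
|\hat\omega|_g\le C,\qquad \hat\omega(\xi,I\xi)\ge c|\xi|_g^2,\qquad |d\kappa|_g\le C\bigl(1+\operatorname{dist}_g(\cdot,D)^{c-1}\bigr).
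\end{equation}

\section{Approximately holomorphic surfaces}\label{s:ah}

\subsection{The line bundles}
Let $\mu_i$ be the radial primitive of $\alpha$ in the tube about $D_i$. By \eqref{eq:Omega}, it equals $-\Re(v\,du)$ up to $|v|$ times a negligible form. At a node the two primitives differ by $d\Re(uv)$. Choose functions $\varphi_i$ on the tubes, vanishing on $D$ and equal to $\pm\frac12\Re(uv)$ near the nodes, so that the forms $\mu_i+d\varphi_i$ agree. They define a primitive $\mu$ of $\alpha$ near $D$, which we extend to $X$ by a cutoff.

The class $A_n$ is trivial on a neighborhood of $D$, so it lifts to $\hat A_n\in H^2_c(X\setminus D,\Z)$. The kernel of $H^2_c(X\setminus D,\R)\to H^2(X,\R)$ is spanned by differences of such lifts. Hence we can arrange that $2\pi\hat A_n/k_n-[\alpha-d\mu]\to0$.

Every class in $H_c^2(X\setminus D,\R)$ orthogonal to $[\omega]$ has a representative $\beta$ with $\beta\wedge\hat\omega=0$. Indeed, for any representative we can write $\beta\wedge\hat\omega=d(\gamma\wedge\hat\omega)$ with $\gamma$ compactly supported, and subtract $d\gamma$. Using a basis of such forms, we get closed forms $\alpha_n\to\alpha$, equal to $\alpha$ on a fixed neighborhood of $D$, with $k_n[\alpha_n-d\mu]=2\pi\hat A_n$ and
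\begin{equation}\label{eq:orth}
\alpha_n\wedge\hat\omega=0.
\end{equation}
There is then a Hermitian line bundle $L_n$ with $c_1(L_n)=A_n$, and a connection of curvature $-ik_n\alpha_n$ which equals $d-ik_n\mu$ on a fixed neighborhood of $D$.

We often write $k=k_n$. Norms and the distance $d_n$ now refer to $g_n=k_ng$. Constants are independent of $n$, which is assumed large.

\subsection{Limits}
We argue by compactness, in the spirit of \cite{Mo}. For $a,b\ge1$, the \emph{flat model} $M$ is the branched cover $(x,y)\mapsto(U,V)=(x^a,y^b)$ of $\C^2$, with ramification locus $D_\infty$. Put
$$\xi=(\Re U,\Im U),\qquad \xi'=(\Re V,-\Im V),\qquad \zeta=\xi+i\xi'\in\C^2.$$
Give $M\setminus D_\infty$ the flat K\"ahler structure with holomorphic coordinates $\zeta$. Its K\"ahler form is $\Re(dU\wedge dV)$. Give the trivial line bundle the connection $d+i\xi'\cdot d\xi$.

\begin{lemma}\label{l:limit}
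For any points $p_n\in X$, a subsequence of $(X,D,g_n,J,L_n,p_n)$ converges to a pointed flat model. In suitable charts and gauges, the convergence is uniform on bounded sets, and smooth on compact subsets of $M\setminus D_\infty$.
\end{lemma}

\begin{proof}
Away from $D$ this is standard, and near the nodes the structure is already flat. In an edge chart, suppose first that $d_n(p_n,D)$ is bounded. Use the coordinates $U=(k\ell)^{1/2}(u-u(p_n))$ and $V=(k/\ell)^{1/2}v$, with $\ell$ evaluated at $u(p_n)$, and the gauge $d-ik\mu_i$. A derivative of a negligible coefficient of order $l$ in $V$ is $O(k^{-1/2b}|V|^{1/b-l})$, which gives the result. If $d_n(p_n,D)\to\infty$, center both coordinates at $p_n$. All derivatives of the coefficients then tend to zero. After a linear change of coordinates and a radial gauge transformation, the limit is the model with $a=b=1$.
\end{proof}

Call a sequence of smooth sections $s_n$ of $L_n$ \emph{asymptotically holomorphic} if
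$$|s_n|+|\nabla s_n|\le C,\qquad \sup|\dbar s_n|\to0,\qquad |\nabla^js_n|\le C_{j,r}\ \text{ where }d_n(\cdot,D)\ge r.$$
In Lemma \ref{l:limit}, such sections subconverge to a holomorphic section over $M\setminus D_\infty$.

The expression $q_i=\ell^{-1}|v|^2$ does not depend on the chart, and defines a function on the tube about $D_i$. As in \cite{AGM}, take fixed cutoffs $\chi_i$ equal to $1$ near $D_i$, and set
$$G_i=\chi_i\exp\bigl(k(-q_i/2+i\varphi_i)\bigr),\qquad s_n^0=\textstyle\sum_iG_i.$$
Where $\chi_i=1$ we have $\nabla G_i=-k(dq_i/2+i\mu_i)G_i$. The form in parentheses is $O(|v|)$ in the metric $g$, and has type $(1,0)$ up to $|v|$ times a negligible form: its flat counterpart is $-i\xi'\cdot d\zeta$. So $s_n^0$ is asymptotically holomorphic. On $D$ all the $G_i$ are real and nonnegative, and one of them equals $1$. Hence there is $r_0\in(0,1)$ such that $|s_n^0|\ge9/10$ wherever $d_n(\cdot,D)\le2r_0$.

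\subsection{Transversality}

\begin{proposition}\label{prop:trans}
There are $\eta>0$ and asymptotically holomorphic, $\eta$--transverse sections $s_n$ with $|s_n-s_n^0|\le1/10$.
\end{proposition}

\begin{proof}
We follow Donaldson's argument, except that near $D$ the reference sections have several peaks. For a point $p$ in a flat model, there is a holomorphic section of norm $\exp(-|\zeta-\zeta(p)|^2/4)$. Cut it off at $|\zeta-\zeta(p)|=R$, and keep the component of its support containing $p$. By Lemma \ref{l:limit} and a diagonal argument, we can transplant these sections to all points $p\in X$, with $R\to\infty$ slowly as $n\to\infty$.

We obtain sections $\sigma_p$ with $|\sigma_p|\ge1/2$ on $B(p,1)$. They satisfy the bounds defining asymptotic holomorphicity, uniformly in $p$, with an extra factor $\exp(-d_n(\cdot,O_p)^2/5)$. Here the set $O_p$ of peaks consists of images of $p$ under the rotations of order $b_i$ of the tubes, and their products near the nodes.

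Choose a maximal $r_0/4$--separated set $\mathcal N$ in $\{d_n(\cdot,D)\ge r_0\}$. The rotations are finitely many uniformly bi-Lipschitz maps, so
$$\#\{p\in\mathcal N: d_n(q,O_p)\le r\}\le Cr^4\qquad(q\in X,\ r\ge1).$$
Thus linear combinations of the $\sigma_p$ with bounded coefficients are asymptotically holomorphic. Moreover, a directed graph of outdegree at most $d$ can be colored with $2d+1$ colors. So, given $\Delta\ge1$, we can color $\mathcal N$ with $N\le C\Delta^4$ colors in such a way that $d_n(p,O_{p'})\ge\Delta$ for distinct $p,p'$ of the same color.

Start with $s=s_n^0$ and a small constant $\eta_0$. Suppose $s$ is $\eta_j$--transverse on the balls $B(p,r_0/4)$ of the first $j$ colors. For each $p$ of the next color, apply Theorem \ref{thm:do} to $s/\sigma_p$ on $B(p,r_0/2)$; the hypothesis on $\dbar$ holds for large $n$ by interpolation. We get $|w_p|\le\eta_j/C$ such that $s+w_p\sigma_p$ is $2\eta_{j+1}$--transverse on $B(p,r_0/4)$, where $\eta_{j+1}=\eta_j|\log\eta_j|^{-m}/C'$.

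Adding all these terms changes $s$ by at most $\eta_j/2$ in $C^1$. On the ball about $p$, the terms with $p'\ne p$ contribute at most $C\eta_je^{-\Delta^2/6}$. Since $|\log\eta_j|\le C(j+1)^2$, this is less than $\eta_{j+1}$ for all $j<N$ once $\Delta$ is large. After $N$ steps, $s$ is $\eta_N$--transverse on $\{d_n(\cdot,D)\ge r_0\}$, and it has changed by at most $2\eta_0\le1/10$. On the rest of $X$ we have $|s|\ge4/5$.
\end{proof}

The zero set $\Sigma_n$ of $s_n$ is an embedded surface in the class $A_n$, at distance at least $2r_0$ from $D$. It has uniformly bounded geometry and a tubular neighborhood of uniform radius. Its tangent planes are asymptotically $J$--complex, so
\begin{equation}\label{eq:small}
\alpha|_{\Sigma_n}>0,\qquad \sup\bigl|(k\hat\omega)|_{\Sigma_n}\bigr|\to0.
\end{equation}

\subsection{A local Lefschetz theorem}

\begin{proposition}\label{prop:conn}
Every point of $X$ lies within bounded distance of $\Sigma_n$. For every $R$ there is $R'$ such that, for large $n$, any two points of $\Sigma_n$ at distance at most $R$ are joined in $\Sigma_n$ by a path of length at most $R'$.
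\end{proposition}

\begin{proof}
By Lemma \ref{l:limit} and transversality, it suffices to show that the zero set $Z$ of each limit section $s$ is nonempty and connected. The section $s$ is within $1/10$ of a sum of at most two Gaussians, one for each component of $D_\infty$, of norms $e^{-|U|^2/2}$ and $e^{-|V|^2/2}$. Let $W\subset M$ be the set where each of the Gaussians present has norm less than $1/4$. It is a product of two connected plane domains, and $|s|<3/5$ on $W$. By the maximum principle, each component of $Z$ is unbounded. Far from the origin at most one Gaussian has norm above $1/10$, so at a distant point of $Z$ all have norm at most $1/5$. Hence each component of $Z$ meets $W$.

Let $\Gamma$ be a compact path in $W$. Put $h=|s|^2e^{\epsilon|\zeta|^2}$, with $0<\epsilon<1/2$ so small that $h<1/2$ on $\Gamma$. The set $S=\{h\le1/2\}$ avoids a uniform neighborhood of $D_\infty$, where $|s|\ge4/5$. Wherever $|s|<\eta$, transversality gives
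$$|d\log h|\ge c\,\eta\,h^{-1/2}e^{\epsilon|\zeta|^2/2}-2\epsilon|\zeta|.$$
Therefore $|d\sqrt h|$ is bounded below outside a compact subset of $S\setminus Z$. The curvature formula shows that $-\log h$ is strictly plurisubharmonic. After a small compactly supported perturbation, $h$ has finitely many critical points in $S\setminus Z$, all nondegenerate and of index at least $2$.

The points which flow down to these critical points form a finite union of manifolds of dimension at most $2$, and a generic $\Gamma$ avoids them. Every other descending gradient line has finite length and ends on $Z$. The component of $Z$ in which it ends is locally constant. Thus $Z\ne\emptyset$, and $\Gamma$ cannot join two different components of $Z$.
\end{proof}

In particular $\Sigma_n$ is connected. Every loop in $X$ is uniformly close to a loop in $\Sigma_n$, so $\pi_1(\Sigma_n)\to\pi_1(X)$ is onto.

\section{Making the surfaces Lagrangian}\label{s:lag}

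Write $\Sigma=\Sigma_n$, $s=s_n$ and $\varpi=k\hat\omega$. By \eqref{eq:small}, $\varpi|_\Sigma$ is small at each point. The next lemma shows that these errors do not accumulate over large regions.

\begin{lemma}\label{l:mean}
There are integrable $3$--forms $\Xi=\Xi_n$ with $\sup_{p}\int_{B(p,1)}|\Xi|\to0$, such that
$$\int_\Sigma\phi\,\varpi=\int_Xd\phi\wedge\Xi\qquad\text{for all }\phi\in C^\infty(X).$$
\end{lemma}

\begin{proof}
Write $\nabla s/s=d\log|s|+i\theta$. As currents, $d\theta=2\pi[\Sigma]-k\alpha_n$. By \eqref{eq:orth},
$$2\pi\int_\Sigma\phi\,\varpi=-\int_Xd\phi\wedge\theta\wedge\varpi.$$
We have $\theta=-(d\log|s|)\circ J+\vartheta$, with $|\vartheta|\le C|\dbar s|/|s|$. Since $\hat\omega-i\kappa$ has type $(2,0)$, every real $1$--form $\lambda$ satisfies $(\lambda\circ J)\wedge\hat\omega=-\lambda\wedge\kappa$. Therefore
$$\theta\wedge\varpi=d\bigl(\log|s|\cdot k\kappa\bigr)-2\pi\Xi,\qquad 2\pi\Xi=\log|s|\cdot k\,d\kappa-\vartheta\wedge\varpi.$$
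The exact term integrates to zero against $d\phi$. There is no boundary contribution, because the singularity along $\Sigma$ is logarithmic and $\kappa$ is bounded near $D$ in a smooth metric.

By transversality, $1/|s|$ and $\log|s|$ have uniformly bounded $L^1$ norms on unit balls. They are bounded near $D$. Moreover $\sup|\dbar s|\to0$, and \eqref{eq:bounds} rescales to
$$|k\,d\kappa|\le Ck^{-c/2}\bigl(1+d_n(\cdot,D)^{c-1}\bigr).$$
The last factor has bounded integral on unit balls, as $D$ has codimension $2$.
\end{proof}

\begin{proposition}\label{prop:prim}
There are smooth $1$--forms $\gamma_n$ on $\Sigma_n$ with $d\gamma_n=\varpi|_{\Sigma_n}$ and $\sup|\gamma_n|\to0$.
\end{proposition}

\begin{proof}
Using bump functions from the flat models, choose a smooth partition of unity $\phi_i$ on $X$ with $|d\phi_i|\le C$, whose supports have bounded diameter and each meet boundedly many others. Put
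$$m_i=\int_\Sigma\phi_i\,\varpi,\qquad c_{ij}=\int_X(\phi_j\,d\phi_i-\phi_i\,d\phi_j)\wedge\Xi.$$
Then $c_{ij}=-c_{ji}$, and $c_{ij}=0$ unless the supports meet. Lemma \ref{l:mean} gives $m_i=\sum_jc_{ij}$ and $\sup|c_{ij}|\to0$.

By Proposition \ref{prop:conn}, we can choose uniformly bounded $2$--forms $\nu_i$ on $\Sigma$, of integral $1$, supported within bounded distance of the support of $\phi_i$. Then
$$\varpi|_\Sigma=\sum_i\bigl(\phi_i\,\varpi|_\Sigma-m_i\nu_i\bigr)+\sum_{i<j}c_{ij}(\nu_i-\nu_j).$$
Each term has integral zero and is uniformly small. By Proposition \ref{prop:conn} again, it is supported in an \emph{intrinsic} ball of $\Sigma$ of bounded radius. Such a ball is covered by a connected union of boundedly many standard coordinate squares. The compactly supported Poincar\'e lemma on these squares gives a uniformly small primitive of the term, supported in their union. These supports have bounded overlap, so the sum of the primitives is uniformly small.
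\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
Pull $\gamma_n$ back to a tubular neighborhood of $\Sigma$ of uniform radius less than $r_0$, and cut it off. The resulting form $\tilde\gamma$ has $\sup|d\tilde\gamma|\to0$, by \eqref{eq:small} and Proposition \ref{prop:prim}. The closed form $\tau_0=\hat\omega-k^{-1}d\tilde\gamma$ vanishes on $\Sigma$ and equals $\hat\omega$ near $D$. Since $|\tau_0-\hat\omega|_g=|d\tilde\gamma|_{g_n}$, it tames $I$ outside $D$ for large $n$, by \eqref{eq:bounds}.

Fix such an $n$. Write $\omega-\hat\omega=d\lambda$, and choose a cutoff $\chi$ equal to $1$ near $D$ and supported away from the tubular neighborhood of $\Sigma$. Put $\tau=\tau_0+\epsilon\,d(\chi\lambda)$. Near $D$ this is $(1-\epsilon)\hat\omega+\epsilon\omega$, which tames $I$. On the remaining compact set it tames $I$ for small $\epsilon>0$.
\end{proof}

\section{Lagrangian classes}\label{s:end}

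\begin{proof}[Proof of Theorem \ref{thm:cone}]
If no $\epsilon$ works, there are classes $A_n\in\Lambda$ for which the conclusion fails, with $2\pi A_n/k_n\to[\Re\Omega]$ and $k_n\to\infty$. Apply Theorem \ref{thm:tech} to a triple $(I',\alpha',\omega')$ from Proposition \ref{prop:deform}, chosen so that $\omega$ tames $I'$. The forms $\tau$ and $\omega$ are cohomologous and both tame $I'$, so the segment between them is symplectic. By Moser's theorem, $\Sigma$ is isotopic to an $\omega$--Lagrangian surface.

It remains to exclude discs, which we may do for $(\Sigma,\tau)$. Choose a generic $\tau$--tame almost-complex structure equal to $I'$ near the zero set $D$ of $\alpha'$. Consider the section of the canonical bundle of $I'$ whose real part is $\alpha'$. It is holomorphic near $D$, and its real part is positive on $\Sigma$. So the Maslov index of a holomorphic disc is $-2$ times its intersection number with the divisor of this section, and is at most $0$. Simple discs are regular, and their moduli spaces have dimension one less than the Maslov index. Hence there are none. By Lazzarini's theorem \cite{La}, the existence of a nonconstant disc would imply that of a simple one. The conclusion therefore holds for $A_n$ when $n$ is large, a contradiction.
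\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
A Lagrangian surface $L$ of genus $g$ satisfies $[\omega]\cdot L=K\cdot L=0$ and $L^2=2g-2$. For $g\ge1$, the adjunction inequality reads $2g-2\ge L^2+|B\cdot L|$ for every Seiberg--Witten basic class $B$ \cite[Section 2.4]{GS}. The classes $K-2E$, where $E$ is the total transform of the exceptional curve of one of the blowups, are basic. Hence $[L]\in\Lambda$.

Conversely, $\Lambda$ contains the transcendental lattice $NS(X)^\perp$, whose real span contains $[\Re\Omega]$. So there are classes $A_n\in\Lambda$ at bounded distance from $n[\Re\Omega]$. Given $A\in\Lambda$, Theorem \ref{thm:cone} applies to both $A_n$ and $A_n+A$ for large $n$. These classes have positive square, so their representatives have genus at least $2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
If $p_g>0$, use Theorem \ref{thm:lattice} and the decomposition of $H_2(X,\Q)$ into its algebraic and transcendental parts. If $p_g=0$, all rational classes are algebraic. In that case $[\omega]^\perp$ is negative definite, which excludes Lagrangians of genus at least $2$.
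\end{proof}

Our construction starts from a closed form which is pointwise orthogonal to the symplectic form, and so it sees only the classes near $H^{2,0}\oplus H^{0,2}$. This leaves two problems.

\begin{question}
Does every class of positive square in $\Lambda$ have a multiple represented by a Lagrangian surface? If $X$ is simply connected, with $p_g>0$ and $[\omega]=K$, is $\Lambda$ generated by Lagrangian spheres, as it is for the Horikawa surfaces of \cite{AAK}?
\end{question}

\end{document}
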